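\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}[dummy]{Example}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
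\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\LPerf}{\mathrm{Perf}^{\log}}
\newcommand{\Qcoh}{\mathrm{Qcoh}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\irs}[1]{\sqrt[\infty]{#1}}

\begin{document}

\title[Excision for parabolic sheaves]{Logarithmic perfect complexes and \\ excision for parabolic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We complete the derived category of parabolic sheaves on a log scheme with respect to small shifts of the weights. The result is a small rigid tensor category, unchanged by log blow-ups and root stacks, which contains both sides of the logarithmic McKay correspondence. Our main theorem is a residue sequence for all of its localizing invariants. It implies that for a log regular scheme the K-theory of this category is the K-theory of the complement of the boundary, and that for a proper log smooth variety over any field all finitary localizing invariants depend on that complement alone. As an application, the diagonal sums of logarithmic Hodge numbers are derived invariants of smooth open varieties in characteristic zero.
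\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Parabolic sheaves on a pair $(X,D)$ are meant to describe sheaves on $U=X\setminus D$ with controlled growth along $D$. Scherotzke, Sibilla and Talpo \cite{SST} proposed that their category should therefore satisfy a form of \emph{excision}: it should forget the boundary, and remember $U$. In this paper we prove such a statement. We show that, once the derived category of parabolic sheaves is completed in a natural way, its algebraic K-theory \emph{is} the K-theory of $U$. For proper $X$ all its other finitary localizing invariants are determined by $U$ as well, although they differ from those of $U$: its Hochschild homology, for instance, is finite dimensional and is given by logarithmic forms. Below we describe the completion, state the results, and compare them with earlier work.

Except where we say so, there is no restriction on the characteristic, and no base field.

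\subsection{Logarithmic perfect complexes}

\subsubsection*{\textbf{The infinite root stack}}
Parabolic sheaves with rational weights on a log scheme $X$ are quasi-coherent sheaves on its infinite root stack $\irs{X}$ \cite{BV,TV}. The evidence for excision offered in \cite{SST} concerns log blow-ups of normal crossings pairs in characteristic zero. One cannot go beyond log blow-ups with the category $\Perf(\irs X)$ itself. Its K-theory contains infinitely many copies of the K-theory of each boundary stratum \cite{SST2}, so it is much bigger than $K(U)$, and it is sensitive to every subvariety of the boundary that one chooses to blow up.

\subsubsection*{\textbf{The completion}}
Suppose for the moment that $X$ has a global chart. A parabolic sheaf $M$ comes with maps $\tau_\eps\colon M\to M(\eps)$ to the sheaves obtained by shifting all weights by $\eps>0$. We say that $M$ is an \emph{almost sheaf} if $M\simeq\varinjlim_{\eps\to 0} M(-\eps)$. This is almost mathematics in the sense of Faltings and Gabber--Ramero \cite{GR}. The large tensor category of almost sheaves was introduced, for toroidal varieties, by Vaintrob \cite{Va}.

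\begin{definition*}[Definition \ref{def:main}]
A \emph{logarithmic perfect complex} on $X$ is a dualizable almost sheaf on $\irs X$. We write $\LPerf(X)$ for their category.
\end{definition*}

The category $\LPerf(X)$ contains $\Perf(\irs X)$, and an almost sheaf $M$ belongs to it precisely when each $\tau_\eps$ factors through an object of $\Perf(\irs X)$ (Proposition \ref{prop:approx}). It is in this sense that we speak of a completion. The condition is a derived analogue of almost finite presentation \cite{GR}, and of q-tameness for persistence modules \cite{CDGO}.

\subsubsection*{\textbf{The main theorem}}
A \emph{localizing invariant} is a functor, such as K-theory, Hochschild homology or topological cyclic homology, that turns Verdier quotients into cofiber sequences. The \emph{interior} of a log scheme is the open set where the log structure is trivial.

\begin{introthm}[Theorem \ref{thm:main}]\label{A}\mbox{}
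\begin{enumerate}
\item Let $X$ be a scheme with the log structure given by divisors $D_1,\dots,D_r$. Let $X'$ and $D_1'$ denote $X$ and $D_1$ with the log structure given by $D_2,\dots,D_r$. For every localizing invariant $E$ there is a cofiber sequence
$$
E(\LPerf(D_1'))\longrightarrow E(\LPerf(X'))\longrightarrow E(\LPerf(X)).
$$
\item If $X$ is a noetherian log regular log scheme with interior $U$, restriction to $U$ is an equivalence of ring spectra
$$
K(\LPerf(X))\simeq K(U).
$$
\end{enumerate}
\end{introthm}

Part (1) needs no regularity or transversality, and the $D_j$ can be arbitrary line bundles with a section. Part (2) covers toroidal varieties, as well as semistable models over discrete valuation rings.

The closest earlier comparison with the interior is due to Nizio\l\ \cite{Ni2}, and concerns $\ell$-adic \'etale K-theory. Ours is integral and involves no sheafification. Logarithmic K-theory has also been constructed in motivic homotopy theory by Binda, Park and {\O}stv{\ae}r \cite{BPO,Pa}, but not as the K-theory of a category of sheaves. Residue sequences as in (1) go back to Hesselholt and Madsen \cite{HM}. Lundemo \cite{Lu} deduced from an abstract realization theorem that, for certain log structures with one generator, the third term comes from some stable category, and he asks for a symmetric monoidal category of modules over a general log ring. Our category is explicit, symmetric monoidal, and functorial in the log scheme.

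\begin{example}
Let $X$ be the spectrum of a discrete valuation ring $V$, with residue field $k$ and fraction field $F$. Then
$$
K(\Perf(\irs X))\simeq K(V)\oplus\bigoplus_{(\bQ/\bZ)\setminus 0}K(k),\qquad\text{whereas}\qquad K(\LPerf(X))\simeq K(F).
$$
The mechanism is the following. Let $k_{(a,b]}$ be the parabolic sheaf equal to $k$ in the weights $(a,b]+\bZ$ and to zero elsewhere. The infinite sum
$$
S=\bigoplus_{n\geq 0}\ \bigoplus_{0\leq j<2^n}k_{(j/2^n,\,(j+1)/2^n]}
$$
is a logarithmic perfect complex, because each $\tau_\eps$ kills all but finitely many summands. If we cut every summand in half we get $S$ back, without its first summand. This Eilenberg swindle removes the contribution of the closed point.
\end{example}

Swindles by repeated subdivision are familiar from controlled algebra \cite{PW}, and related vanishing statements appear in the K-theory of sheaves and cosheaves on the line \cite{Ef,KNP}. The main difficulty for us comes from the corners of the boundary, where the finiteness condition only allows all the weights to be shifted at once. We overcome it in Proposition \ref{prop:separate}.

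\subsection{Independence of the boundary}
Part (2) of Theorem \ref{A} is false for Hochschild homology. Excision nonetheless holds for all finitary invariants, and for arbitrary changes of the boundary.

\begin{introthm}[Theorem \ref{thm:independence} and Corollary \ref{cor:hodge}]\label{B}
Let $X$ and $Y$ be proper log smooth schemes over a field $k$, with interiors $U$ and $V$. An isomorphism $U\cong V$, or just a $k$-linear equivalence $\Perf(U)\simeq\Perf(V)$, induces an equivalence
$$
E(\LPerf(X))\simeq E(\LPerf(Y))
$$
for every finitary localizing invariant $E$ of $k$-linear categories. In characteristic zero the numbers
$$
\sum_{p-q=i}\dim H^q(X,\Omega^p_X(\log D)),\qquad i\in\bZ,
$$
computed on any simple normal crossings compactification $(X,D)$ of a smooth variety $U$, depend only on $\Perf(U)$.
\end{introthm}

No morphism between $X$ and $Y$ is needed, and neither is weak factorization. The idea of testing a logarithmic motive against smooth proper varieties is taken from Annala, Hoyois and Iwasa \cite{AHI}, who use it to prove that logarithmic cohomology theories do not depend on the compactification; see also \cite{AP}.

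\subsection{The McKay correspondence}
The logarithmic McKay correspondence of \cite{SST} compares $\irs X$ with the reduced valuativization $X_\infty^\val$ of a semistable degeneration, obtained by extracting roots on the base and then taking all log blow-ups. After completion the comparison becomes canonical and monoidal, and holds for any log structure.

\begin{introthm}[Theorems \ref{thm:invariance} and \ref{thm:mckay}]\label{C}
Pullback along a log blow-up or a root stack is an equivalence on logarithmic perfect complexes. If $X$ is vertical over a base with a chart by $\bN$, there are fully faithful tensor functors
$$
\Perf(\irs X)\longrightarrow\LPerf(X)\longleftarrow\Perf(X_\infty^\val),
$$
and locally on $X$ both have dense image.
\end{introthm}

For toroidal varieties in characteristic zero the first assertion follows from a theorem of Vaintrob \cite{Va}, proved through mirror symmetry; see also \cite{BH,KZ}. We give a short direct proof, which applies for example to the central fiber of a degeneration. For sheaves on all root stacks and log blow-ups at once, without completion, see \cite{DHKRS}.

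\subsection{Future directions}
Theorem \ref{B} is a statement about invariants. We prove that the categories themselves agree only for toroidal changes of the boundary. For general crepant changes this would contain the Bondal--Orlov conjecture on flops, and we make no progress on that conjecture. In another direction, it would be interesting to compare the topological K-theory of $\LPerf(X)$ with the Kato--Nakayama space of an arbitrary complex log scheme.

\subsection*{Notations and conventions}
Categories of sheaves are stable $\infty$-categories, and all functors and fiber products are derived. Schemes are quasi-compact and quasi-separated, and may be derived. Log structures are fine and saturated; on a derived scheme or stack, this means a morphism to Olsson's stack $\cT or$ \cite{Ol}. Monoids are fine, saturated and sharp. An element of a monoid is \emph{interior} if it lies in no proper face. Weights and the numbers $\eps,\delta,\eta$ are rational. K-theory is non-connective.

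\section{Preliminaries}

\subsection{Root stacks}
For a monoid $P$ set $\cA_P=[\Spec\bZ[P]/\Spec\bZ[P^\gp]]$. These stacks form an \'etale cover of $\cT or$. A \emph{chart} of $X$ is a strict morphism $X\to\cA_P$. A chart with $P=\bN^r$ is a list $D_1,\dots,D_r$ of line bundles with a section. We call these \emph{divisors}, and also write $D_j$ for the derived zero locus.

Let $P_\bQ\subseteq P^\gp_\bQ$ be the cone spanned by $P$. The infinite root stack of $\cA_P$ is $[\Spec\bZ[P_\bQ]/\Spec\bZ[P_\bQ^\gp]]$, and its quasi-coherent sheaves form the derived category of $P_\bQ^\gp$-graded $\bZ[P_\bQ]$-modules. These stacks glue over $\cT or$, and by pullback we obtain $\pi\colon\irs X\to X$. If $X$ has a chart, then
\begin{equation}\label{eq:tensor}
\Qcoh(\irs X)\simeq\Qcoh(X)\otimes_{\Qcoh(\cA_P)}\Qcoh(\irs{\cA_P}).
\end{equation}
Indeed both sides satisfy Zariski descent, and if $X=\Spec A$ maps to $\Spec\bZ[P]$ both consist of the $P^\gp_\bQ/P^\gp$-graded modules over $A\otimes_{\bZ[P]}\bZ[P_\bQ]$. Thus colimit preserving $\Qcoh(\cA_P)$-linear functors, and linear transformations between them, can be constructed in the \emph{universal case} $X=\cA_P$.

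Each $m\in P_\bQ^\gp$ gives a line bundle $\cO(m)$, and each $q\in P_\bQ$ gives a map $t^q\colon\cO(m)\to\cO(m+q)$. The objects $\pi^*V\otimes\cO(m)$ with $V\in\Perf(X)$ are compact generators of \eqref{eq:tensor}, and they generate $\Perf(\irs X)$ as a thick subcategory.

\subsection{Log modifications}
Let $\Sigma$ be a finite rational subdivision of the dual cone $P^\vee$, and let $\Lambda$ be a lattice with $P^\gp\subseteq\Lambda\subseteq P^\gp_\bQ$. We write $\cA_{\Sigma,\Lambda}$ for the quotient by its torus of the toric scheme with fan $\Sigma$ and character lattice $\Lambda$.

\begin{definition}
A morphism of log stacks $Y\to X$ is a \emph{log alteration} if, \'etale locally on $X$, it is pulled back from some $\cA_{\Sigma,\Lambda}\to\cA_P$. It is a \emph{log modification} if one can take $\Lambda=P^\gp$.
\end{definition}

Log blow-ups are log modifications, and finite root stacks are log alterations. We will use resolution of singularities in the following form.

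\begin{proposition}[Kato, Nizio\l]\label{prop:resolution}
A noetherian log regular log scheme $X$ has a log modification $Y$, with the same interior, such that $Y$ is a regular scheme whose log structure is given by a simple normal crossings divisor. If $X$ is log smooth over a field, then $Y$ and its closed strata are smooth.
\end{proposition}

The log blow-up is constructed in \cite[Section 5]{Ni}. It agrees with the derived pullback by the Tor-independence theorem \cite[(6.1)]{Kato}.

\subsection{Almost sheaves}
Let $\fm\subseteq\bZ[P_\bQ]$ be the ideal spanned by the interior monomials. It is the radical ideal of the boundary, so it glues over $\cT or$, and pulls back to an object $\fm$ on $\irs X$ with a map to $\cO$. In a chart, if $\varpi\in P$ is interior, then
\begin{equation}\label{eq:m}
\fm\simeq\varinjlim_n\cO(-\varpi/n).
\end{equation}
In particular $\fm\otimes\fm\simeq\fm$.

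\begin{definition}
An object $M\in\Qcoh(\irs X)$ is an \emph{almost sheaf} if $\fm\otimes M\to M$ is an equivalence. Almost sheaves form a presentable symmetric monoidal category $\Qcoh^a(X)$, with unit $\fm$.
\end{definition}

The functor $\fm\otimes-$ is right adjoint to the inclusion of $\Qcoh^a(X)$. The definition makes sense for log algebraic stacks, and $\Qcoh^a$ satisfies descent for strict smooth covers. The pullback of an almost sheaf along a morphism of log schemes is its usual pullback, tensored with $\fm$. This is a symmetric monoidal functor, by \eqref{eq:m} and because adding any element to an interior one gives an interior element.

\subsection{Localizing invariants}
Fix a commutative base ring $R$, for example $\bZ$. A \emph{localizing invariant} is a functor $E$ from small idempotent complete $R$-linear stable categories to a stable category, such that $E(0)=0$ and $E(\cD)\to E(\cC)\to E(\cC/\cD)$ is a cofiber sequence for every thick subcategory $\cD\subseteq\cC$ \cite{BGT}. Here the quotient is idempotent completed. We call $E$ \emph{finitary} if it preserves filtered colimits. Localizing invariants are additive: a fiber sequence of exact functors $F'\to F\to F''$ gives $E(F)\simeq E(F')+E(F'')$.

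Two elementary facts will be used often. A morphism vanishes in $\cC/\cD$ if and only if it factors through an object of $\cD$. Moreover:
\begin{enumerate}
\item[$(*)$] if $f$ and $g$ are composable morphisms of fiber sequences, $f$ is zero on the third terms and $g$ is zero on the first terms, then $gf$ is zero on the middle terms.
\end{enumerate}

\begin{lemma}\label{lem:mv}
Let $\cM,\cT\subseteq\cL$ be thick subcategories that together generate $\cL$, and let $\cN=\cM\cap\cT$. Assume that every morphism in $\cL/\cN$ from an object of $\cM$ to an object of $\cT$ is zero. Then $E(\cL)$ is the pushout of $E(\cM)\leftarrow E(\cN)\to E(\cT)$ for every localizing invariant $E$.
\end{lemma}

\begin{proof}
The categories $\cM/\cN$ and $\cT/\cN$ are full subcategories of $\cL/\cN$, and by assumption they form a semiorthogonal decomposition. Hence $E(\cL/\cN)\simeq E(\cM/\cN)\oplus E(\cT/\cN)$, which is the assertion.
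\end{proof}

\section{Setup and statement of the main theorem}

\begin{definition}\label{def:main}
The category $\LPerf(X)$ of \emph{logarithmic perfect complexes} is the full subcategory of dualizable objects in $\Qcoh^a(X)$.
\end{definition}

This category is essentially small, stable and idempotent complete. It equals $\Perf(X)$ if the log structure is trivial.

Assume that $X$ is a log scheme with a chart, and fix an interior element $\varpi\in P$. We put
$$
M(\eps)=M\otimes\cO(\eps\varpi),\qquad\tau_\eps=t^{\eps\varpi}\colon M\to M(\eps).
$$
An almost sheaf is called \emph{finite} if it has the form $\fm\otimes F$ with $F\in\Perf(\irs X)$.

\begin{proposition}\label{prop:approx}\mbox{}
\begin{enumerate}
\item The functor $\fm\otimes-\colon\Perf(\irs X)\to\LPerf(X)$ is fully faithful.
\item For $M\in\Qcoh^a(X)$ the following are equivalent:
\begin{enumerate}
\item $M$ is dualizable;
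\item for all $\eps>0$, the map $\tau_\eps$ factors through a finite object;
\item for all $\eps>0$, the map $\tau_\eps$ factors through a dualizable object.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eq:m} we have $\Hom(\fm\otimes F,\fm\otimes G)\simeq\varprojlim_n\Hom(F,G(1/n))$. It suffices to treat $F=\cO$ and $G=\pi^*V\otimes\cO(m)$. In the universal case $\pi_*\cO(m+\varpi/n)$ is spanned by the $u\in P^\gp$ such that $u+m+\varpi/n\in P_\bQ$. The facets of $P_\bQ$ are defined by finitely many functionals that are integral on $P^\gp$. So for all large $n$ this condition on $u$ is equivalent to $u+m\in P_\bQ$, and $\Hom(F,G)\to\Hom(F,G(1/n))$ is an equivalence.

(2) Assume (a), and write $M$ as a filtered colimit of perfect complexes $F_\alpha$. By compactness, the composite of $\cO(-\eps\varpi)\to\fm$ with the coevaluation $\fm\to M^\vee\otimes M$ lifts to some $M^\vee\otimes F_\alpha$. Tensoring with $\fm$ and transposing, we factor $\tau_\eps$ as $M(-\eps)\to\fm\otimes F_\alpha\to M$. This gives (b), which implies (c).

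Assume (c), and fix $N\in\Qcoh^a(X)$. Let $C(M)$ be the cone of the map of internal Homs $\underline{\Hom}(M,\fm)\otimes N\to\underline{\Hom}(M,N)$ in $\Qcoh^a(X)$. The contravariant functor $C$ kills dualizable objects, and sends $\tau_\eps$ to $\tau_\eps\colon C(M)(-\eps)\to C(M)$. These maps are therefore zero, and $C(M)\simeq\varinjlim_n C(M)(-1/n)=0$. As $N$ is arbitrary, $M$ is dualizable.
\end{proof}

\begin{remark}
Real weights are automatically present in $\LPerf(X)$. For $u\in P^\gp_\bR$, the colimit of the $\cO(m)$ over the rational $m$ with $u-m$ interior is an invertible almost sheaf.
\end{remark}

Here are our two basic results.

\begin{theorem}\label{thm:invariance}
For every log alteration $f\colon Y\to X$, the functor $f^*$ is an equivalence of symmetric monoidal categories $\Qcoh^a(X)\simeq\Qcoh^a(Y)$. Consequently $\LPerf(X)\simeq\LPerf(Y)$.
\end{theorem}

\begin{theorem}\label{thm:main}\mbox{}
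\begin{enumerate}
\item Let $X$ be an $R$-scheme with the log structure given by divisors $D_1,\dots,D_r$. Let $X'$ and $D'_1$ be $X$ and $D_1$ with the log structure given by $D_2,\dots,D_r$, and let $i\colon D_1'\to X'$ and $\rho\colon X\to X'$ be the natural maps. For every localizing invariant $E$ there is a cofiber sequence
$$
E(\LPerf(D_1'))\xrightarrow{\ i_*\ }E(\LPerf(X'))\xrightarrow{\ \rho^*\ }E(\LPerf(X)).
$$
It is induced by a diagram of $\LPerf(X')$-linear functors, which is compatible with strict pullback.
\item Let $X$ be noetherian and log regular, with interior $U$. Then the restriction $K(\LPerf(X))\to K(U)$ is an equivalence. If $X$ is log smooth over a field $k$, the same holds for the invariant $K(\Perf(S)\otimes_k-)$, where $S$ is any smooth $k$-scheme.
\item If $X$ is regular and $\sum D_j$ has simple normal crossings, these equivalences identify the K-theory sequence in \textup{(1)} with the localization sequence of the closed subscheme $D_1\cap X^\circ$ of $X^\circ=X\setminus(D_2\cup\dots\cup D_r)$.
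\end{enumerate}
\end{theorem}

Part (1) is proved in Section \ref{sec:nc}, and everything else in Section \ref{sec:global}. We first explain how these statements lead to excision.

\subsection*{Independence of the boundary}

\begin{theorem}\label{thm:independence}
Let $X$ and $Y$ be proper log smooth schemes over a field $k$, with interiors $U$ and $V$. A $k$-linear equivalence $\Perf(U)\simeq\Perf(V)$ induces an equivalence $E(\LPerf(X))\simeq E(\LPerf(Y))$ for every finitary localizing invariant $E$ of $k$-linear categories.
\end{theorem}

\begin{proof}
It is enough to take for $E$ the universal finitary localizing invariant $\cU$, with values in noncommutative motives over $k$. By a theorem of Cisinski and Tabuada \cite{CT}, for a smooth proper $k$-scheme $S$ and any $k$-linear category $\cC$ there is a natural equivalence of spectra
$$
\Hom(\cU(\Perf(S)),\cU(\cC))\simeq K(\Perf(S)\otimes_k\cC).
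$$
Let $\cG$ be the thick subcategory generated by the motives $\cU(\Perf(S))$ of such schemes. By Theorem \ref{thm:main}(2), the map $\cU(\LPerf(X))\to\cU(\Perf(U))$ becomes an equivalence after applying $\Hom(G,-)$, for every $G\in\cG$.

On the other hand $\cU(\LPerf(X))$ lies in $\cG$. To see this, we may assume by Proposition \ref{prop:resolution} and Theorem \ref{thm:invariance} that the boundary has simple normal crossings with smooth strata, and then we apply Theorem \ref{thm:main}(1) inductively. So $\cU(\LPerf(X))$ represents the restriction to $\cG$ of the functor $\Hom(-,\cU(\Perf(U)))$. The same holds for $Y$ and $V$, and the Yoneda lemma finishes the proof.
\end{proof}

Next we compute Hochschild homology. For logarithmic Hochschild--Kostant--Rosenberg theorems in other settings see \cite{Va,BLPO}.

\begin{proposition}\label{prop:hkr}
Let $X$ be a smooth proper variety over a field $k$ of characteristic zero, with the log structure given by a simple normal crossings divisor $D=\sum_{j=1}^r D_j$. Then
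$$
\dim\HH_i(\LPerf(X))=\sum_{p-q=i}\dim H^q(X,\Omega_X^p(\log D)).
$$
\end{proposition}

\begin{proof}
Write $H_*(-)=\HH_*(\LPerf(-))$. We first replace $X$ by an affine open set on which each $D_j$ has an equation $f_j$. We claim that the ring homomorphism $H_*(X)\to\HH_*(U)=\Omega^*(U)$ is injective, with image the logarithmic forms. For $r=0$ this is the classical theorem, and we may assume the claim for $X'$ and $D_1'$. The map $i_*$ vanishes after restriction to $U$, so it vanishes. We obtain exact sequences
$$
0\to H_p(X')\to H_p(X)\xrightarrow{\ \partial\ }H_{p-1}(D_1')\to0,
$$
in which $\partial$ is $H_*(X')$-linear. Let $\lambda\in H_1(X)$ be the Dennis trace of $f_1\in K_1(U)=K_1(\LPerf(X))$. Up to sign $\lambda$ restricts to $d\log f_1$, and $\partial\lambda=\pm1$ by Theorem \ref{thm:main}(3). Since $H_*(X')\to H_*(D'_1)$ is onto, each $x\in H_*(X)$ can be written as $\alpha+\lambda\beta$ with $\alpha,\beta\in H_*(X')$. This identifies the image. If $x$ restricts to zero on $U$, then its residue $\beta|_{D_1}=\pm\partial x$ is zero. So $x$ lies in $H_*(X')$, and $x=0$.

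We return to the proper case. By Theorem \ref{thm:main}(1) and induction, $\HH(\LPerf(-))$ satisfies Zariski descent on $X$. Hence there is a spectral sequence
$$
H^q(X,\Omega^p_X(\log D))\Longrightarrow H_{p-q}(X),
$$
and we have to show that it degenerates. On the affine open sets above, the Connes operator is the de Rham differential, and the logarithmic de Rham complex is quasi-isomorphic to the de Rham complex of the interior \cite{De}. As these complexes are bounded, $\LPerf(X)\to\Perf(U)$ induces an equivalence on periodic cyclic homology, first locally and then globally. Therefore $\dim H_*(X)\geq\dim H^*_{\mathrm{dR}}(U)$. By Deligne's degeneration theorem \cite{De}, the right-hand side is the total dimension of the initial page.
\end{proof}

\begin{corollary}\label{cor:hodge}
Let $U$ be a smooth variety over a field of characteristic zero. The numbers in Proposition \ref{prop:hkr}, for a simple normal crossings compactification of $U$, depend only on the $k$-linear category $\Perf(U)$.
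\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:independence} to Hochschild homology.
\end{proof}

\section{The case of divisors}\label{sec:nc}

This section is devoted to the proof of Theorem \ref{thm:main}(1). Thus $P=\bN^r$, with basis $e_1,\dots,e_r$, and $\varpi=\one=(1,\dots,1)$. We abbreviate
$$
\cL=\LPerf(X),\qquad M\langle s\rangle=M\otimes\cO(s),\qquad t_j^\eps=t^{\eps e_j}.
$$
The plan is to cover the circle of weights along $D_1$ by arcs, and to apply Lemma \ref{lem:mv}.

\subsection{Parabolic sheaves as diagrams}
In the universal case, $\Qcoh(\irs X)$ is the derived category of diagrams of abelian groups indexed by the poset $\bQ^r$. In general an object $M$ has \emph{values} $M_s=\pi_*M\langle s\rangle$ for $s\in\bQ^r$, and these detect equivalences. It is an almost sheaf if and only if it is left continuous, that is $M_s\simeq\varinjlim_\eps M_{s-\eps\one}$. This is the same as left continuity in each variable separately. Let $h_u$ be the pullback of the diagram equal to $\bZ$ on the open orthant $\{s\mid s_j>u_j\text{ for all }j\}$ and to zero elsewhere. The finite objects form the thick subcategory generated by the $\pi^*V\otimes h_u$, with $V\in\Perf(X)$.

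An \emph{arc} is an interval $I=(a,b]$ of $\bQ$ with $a<b<a+1$. Fix a direction $j$. We say that $M$ is \emph{supported on $I$} if $M_s=0$ for $s_j\notin I+\bZ$. We say that $M$ is \emph{constant on $I$} if $M_s\to M_{s+\eps e_j}$ is an equivalence whenever $s_j$ and $s_j+\eps$ lie in $I$. For $y\in\bQ$ we write $M_y$ for the object in $r-1$ variables obtained by setting $s_j=y$.

Let $D'_j$ be $D_j$ with the log structure given by the other divisors, and let $i$ be its inclusion. For $a\leq b<a+1$ there is a functor
$$
\gr_{a,b}\colon\Qcoh(\irs X)\to\Qcoh(\irs{D_j'}),\qquad i_*\gr_{a,b}M\simeq\mathrm{cone}(M_a\to M_b),
$$
natural in $a$ and $b$. In the universal case it is the left derived functor of $M\mapsto\bigoplus_{n\in\bZ}\mathrm{coker}(M_{a+n}\to M_{b+n})$, which is a graded module killed by $t_j$. It takes $h_u$ either to zero or to a line bundle twist of an object of the same kind, so it preserves finite objects. The same is true of $M\mapsto M_y$.

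\begin{lemma}\label{lem:arc}
For an arc $I=(a,b]$ there is a fully faithful functor
$$
\iota_I\colon\Fun\big(I,\Qcoh(\irs{D_j'})\big)\to\Qcoh(\irs X),\qquad(\iota_IV)_y=i_*V_y\ \text{ for }y\in I,
$$
whose image consists of the objects supported on $I$. Its left adjoint $\gr_I$ sends $M$ to the diagram $y\mapsto\gr_{a,y}M$.
\end{lemma}

\begin{proof}
In the universal case, an $I$-diagram of graded modules killed by $t_j$ is the same thing as a diagram of abelian groups on $\bQ^r$ that vanishes for $s_j\notin I+\bZ$. The inclusion of these diagrams is exact and linear, and its left adjoint is given by the cokernels above. We derive this adjunction, and tensor it with $\Qcoh(X)$. The counit is an equivalence, since $(\iota_IV)_a=0$ and $i_*$ is conservative. The unit is $M_y\to\mathrm{cone}(M_a\to M_y)$ for $y\in I$, and $M_y\to0$ for $y\notin I+\bZ$. So it is an equivalence exactly when $M$ is supported on $I$.
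\end{proof}

\subsection{Reindexing the weights}
Let $\psi\colon\bQ\to\bQ$ be non-decreasing, with $\psi(y+1)=\psi(y)+1$. Precomposition with $\psi$ in direction $j$ is a linear functor in the universal case, so it induces a functor $\psi^*$ with $(\psi^*M)_y=M_{\psi(y)}$. This is functorial for the order on such maps: $\psi\leq\psi'$ gives a transformation $\psi^*\to\psi'^*$, and $\id\leq\id+\eps$ gives $t_j^\eps$.

We call $\psi$ \emph{admissible} if $(0,1]$ is a finite union of arcs on each of which $\psi$ is affine with positive slope. Jumps are allowed.

\begin{lemma}\label{lem:reindex}
If $\psi$ is admissible, then $\psi^*$ preserves $\cL$.
\end{lemma}

\begin{proof}
Since $\psi$ is left continuous, $\psi^*$ preserves almost sheaves and sends each $h_u$ to some $h_{u'}$. So it preserves finite objects. Let $0<c\leq1$ be a lower bound for the slopes. Then $\psi(y)+c\eps\leq\psi(y+\eps)$, so the map $\tau_\eps$ of $\psi^*M$ factors through $\psi^*(\tau_{c\eps})\colon\psi^*M\to\psi^*(M(c\eps))$. Now apply Proposition \ref{prop:approx}.
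\end{proof}

\begin{lemma}\label{lem:cut}
Let $M,T\in\cL$, with $T$ supported on the arc $(a,b]$ in direction $j$, and let $0<\eps<1/4$.
\begin{enumerate}
\item For $a<c<b$ there is a functorial fiber sequence $T_{>c}\to T\to T_{\leq c}$ in $\cL$, whose outer terms are supported on $(c,b]$ and on $(a,c]$.
\item If $b-a<\eps$, then $t_j^\eps$ is zero on $T$.
\item The fiber of $t_j^\eps\colon M\to M\langle\eps e_j\rangle$ is an extension of two objects of $\cL$, each supported on an arc in direction $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\psi$ map $(b-1,c]$ affinely onto $(b-1,a]$ and be the identity on $(c,b]$. Then $\psi\leq\id$, and we set $T_{>c}=\psi^*T$.

(2) Let $\psi$ map $(a,a+\eps]$ affinely onto $(b,a+\eps]$ and be the identity on $(a+\eps,a+1]$. Then $\id\leq\psi\leq\id+\eps$ and $\psi^*T=0$.

(3) Choose an admissible $\psi$ between $\id$ and $\id+\eps$, equal to the former on $(0,1/4]$ and to the latter on $(1/2,3/4]$. Take the fibers of $M\to\psi^*M$ and of $\psi^*M\to M\langle\eps e_j\rangle$.
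\end{proof}

From now on the direction is $j=1$ unless we specify otherwise. Let $\cT_I\subseteq\cL$ be the subcategory of objects supported on the arc $I$.

\begin{proposition}\label{prop:swindle}
For every arc $I$ and every localizing invariant $E$ we have $E(\cT_I)=0$.
\end{proposition}

\begin{proof}
Cutting repeatedly at midpoints, we obtain from $T\in\cT_I$ one object for each of $2^n$ equal subarcs of $I$. Let $G_n(T)$ be their direct sum. Then $G_0=\id$, and there are fiber sequences of exact functors
$$
G_n'\to G_n\to G_n'',\qquad G'_n\oplus G''_n= G_{n+1}.
$$
Let $G$, $G'$ and $G''$ be the direct sums over all $n\geq0$, formed in $\Qcoh^a(X)$. By Lemma \ref{lem:cut}(2), a given $\tau_\eps$ is zero on all but finitely many summands. So by Proposition \ref{prop:approx} the three functors take values in $\cT_I$. Additivity gives $E(G)\simeq E(G'\oplus G'')$, while $G\simeq\id\oplus G'\oplus G''$. Hence the identity of $E(\cT_I)$ is zero.
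\end{proof}

\subsection{Separating the variables}
Let $\cF\subseteq\cL$ consist of the \emph{step objects}, namely those that are constant on all the arcs $(l/n,(l+1)/n]$, $l\in\bZ$, for some $n\geq2$. This is a thick subcategory. It is stable under twists and contains the finite objects.

\begin{lemma}\label{lem:values}
Let $M\in\cL$, let $a\leq b<a+1$, and let $0<\eta<1$. If $M$ is constant on $(b-\eta,b]$, then $M_b\in\LPerf(X')$. If $M$ is also constant on $(a-\eta,a]$, then $\gr_{a,b}M\in\LPerf(D_1')$. In particular both conclusions hold for all $M\in\cF$.
\end{lemma}

\begin{proof}
Let $\Phi$ be either of the two functors. It preserves almost sheaves and finite objects, and it commutes with the twists and the maps $t_j^\eps$ in the directions $j\neq1$. For $\eps<\eta$ it inverts $t_1^\eps\colon M\langle-\eps e_1\rangle\to M$. So the map $\tau_\eps$ of $\Phi(M)$ is the image under $\Phi$ of the map $\tau_\eps$ of $M\langle-\eps e_1\rangle$, and it factors through a finite object.
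\end{proof}

Proposition \ref{prop:approx} gives information only when all the weights are shifted simultaneously. The next result, which is the heart of the proof, lets us shift just one.

\begin{proposition}\label{prop:separate}
For every $M\in\cL$ and $\eta>0$, the map $t_1^\eta\colon M\to M\langle\eta e_1\rangle$ factors through a step object.
\end{proposition}

\begin{proof}
Say that $M$ has \emph{width at most $\eta$} if $t_1^\eta$ vanishes on $M$ in $\cL/\cF$. This property is inherited by twists and retracts, and by $(*)$ the bounds add up in extensions. We must show that every object has width zero, meaning width at most $\eta$ for all $\eta>0$.

{\bf First step.} Let $T\in\cL$ be supported on an arc $(a',b']$ in a direction $j\neq1$. We show that $T$ has width zero. The idea is to round up the first weight along a tilted line, so that moving in direction $j$ forces a move in direction $1$.

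Choose an arc $I=(a,b]$ with $a<a'$ and $b'<b$, and an integer $n\geq2$. For $s_j\in I$ put
$$
\theta(s)=\Big(\frac{\lceil ns_1\rceil+s_j-a}{n},\,s_2,\dots,s_r\Big).
$$
This is a monotone self-map of the slab $\{s_j\in I\}$, and it commutes with integral translations in the other directions. By Lemma \ref{lem:arc}, precomposition with $\theta$ defines a $\Qcoh(X)$-linear functor $\theta^*$ on the objects supported on $I$ in direction $j$. Let $N=\theta^*T$. It is left continuous in each variable, and constant on the arcs $(l/n,(l+1)/n]$ in direction $1$. Since $s\leq\theta(s)\leq s+\frac2ne_1$, the map $t_1^{2/n}$ of $T$ factors through $N$. So it suffices to prove that $N$ is dualizable.

Let $0<\eps<a'-a$ and $\delta=\eps/n$. Then $T(\delta)$ and $N(\eps)$ are supported on $I$. For $s_j\in I$ we have $N(\eps)_s=T_{\theta(s+\eps\one)}$, where $\theta$ is given by the same formula; both sides vanish if $s_j+\eps>b$. The inequalities
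$$
\theta(s)\leq\theta(s)+\delta\one\leq\theta(s+\eps\one)
$$
factor the map $\tau_\eps$ of $N$ as
$$
\theta^*T\xrightarrow{\ \theta^*(\tau_\delta)\ }\theta^*(T(\delta))\longrightarrow N(\eps).
$$
Now $\tau_\delta\colon T\to T(\delta)$ factors through a finite object $F$. As its target is supported on $I$, it factors through $\iota_I\gr_IF$. We are left to check that $\theta^*\iota_I\gr_IF$ is finite, and we may take $F=h_u$. If $\gr_Ih_u\neq0$, then after an integral translation we have $a\leq u_j<b$. In this case $\theta^*\iota_I\gr_Ih_u$ is the pullback of the diagram equal to $\bZ$ on the set
$$
\{s\mid\lceil ns_1\rceil+s_j-a>nu_1,\quad u_j<s_j\leq b,\quad s_l>u_l\text{ for }l\neq1,j\}.
$$
This set is a union of at most two disjoint boxes, each defined by conditions $s_1>c$, $y<s_j\leq y'$ and $s_l>u_l$. A box corresponds to the cone of a map between two objects $h_v$. So our object is finite, and $N$ is dualizable by Proposition \ref{prop:approx}.

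{\bf Second step.} Let $M\in\cL$ be arbitrary, let $0<\eps<1/4$, and let $Q$ be the fiber of $\tau_\eps=t_1^\eps\cdots t_r^\eps$ on $M$. Then $Q$ is an iterated extension of twists of the fibers $Q_j$ of the maps $t_j^\eps$. For $j\neq1$ the object $Q_j$ has width zero, by Lemma \ref{lem:cut}(3) and the first step. The object $Q_1$ is a shifted twist of $M\otimes\cO/t_1^\eps$, so it is killed by $t_1^\eps$. Thus $Q$ has width at most $2\eps$. By Proposition \ref{prop:approx} the map $\tau_\eps$ is zero in $\cL/\cF$, so in this quotient $M$ is a retract of $Q$. Hence $M$ has width at most $2\eps$.
\end{proof}

\subsection{Conclusion of the proof}\label{sec:conclusion}
Divide the circle of weights into the three arcs
$$
A=(-\tfrac13,0],\qquad B=(0,\tfrac13],\qquad C=(\tfrac13,\tfrac23],
$$
and let $I=A\cup B$. Let $\cM\subseteq\cL$ consist of the objects that are constant on $B$, and set $\cT=\cT_I$ and $\cN=\cM\cap\cT$. Note that $\cT_A\subseteq\cN$. We study the square of inclusions
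\begin{equation}\label{eq:square}
\begin{gathered}
\xymatrix{\cN\ar[r]\ar[d]&\cT\ar[d]\\ \cM\ar[r]&\cL.}
\end{gathered}
\end{equation}
For an object $W$ on $\irs{D_1'}$ let $\underline W$ be the constant $I$-diagram with value $W$, and put $\kappa(W)=\iota_I\underline W$. For $M\in\cM$ put $\ev(M)=M_{1/3}$.

\begin{lemma}\label{lem:corners}
The functors $\rho^*\colon\LPerf(X')\to\cM$ and $\kappa\colon\LPerf(D_1')\to\cN$ are well defined, and are inverted by every localizing invariant $E$. They identify the map $E(\cN)\to E(\cM)$ with $E(i_*)$.
\end{lemma}

\begin{proof}
The object $\rho^*V$ has the constant value $V$ on $(0,1]$. So it lies in $\cM$, and $\ev\circ\rho^*\simeq\id$. By Lemma \ref{lem:values} the functor $\ev$ takes $\cM$ to $\LPerf(X')$. Define periodic maps $\alpha\leq\beta$ by $\alpha(y)=\min(y,1/3)$ and $\beta(y)=1/3$ for $y\in(0,1]$. For $M\in\cM$ there are natural maps
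$$
\rho^*\ev(M)\simeq\beta^*M\xleftarrow{\ \simeq\ }\alpha^*M\longrightarrow M.
$$
The last one is an equivalence on $B$, so its cone lies in $\cT_{(1/3,1]}$. By additivity and Proposition \ref{prop:swindle}, the maps $E(\rho^*)$ and $E(\ev)$ are mutually inverse.

The functor $\kappa$ preserves finite objects. Indeed $i^*\Perf(X)$ generates $\Perf(D_1)$, and $\kappa$ sends an orthant to a box. The map $\tau_\eps$ of $\kappa(W)$ factors through $\kappa(\tau_\eps)$, so $\kappa$ takes $\LPerf(D'_1)$ to $\cN$. Conversely, if $\iota_IV\in\cN$, then $V_{1/3}$ lies in $\LPerf(D_1')$ by Lemma \ref{lem:values}. This gives a left inverse to $\kappa$. The fiber of the natural map $\iota_IV\to\kappa(V_{1/3})$ lies in $\cT_A$, so $E(\kappa)$ is an equivalence as before. Finally $\ev\circ\kappa\simeq i_*$.
\end{proof}

\begin{lemma}\label{lem:generate}
The subcategories $\cM$ and $\cT$ generate $\cL$.
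\end{lemma}

\begin{proof}
Let $\cL'$ be the thick subcategory that they generate. It contains $\cT_A$, $\cT_B$ and $\cT_C$. By Lemma \ref{lem:cut}(1) it then contains every object of $\cL$ supported on an arc.

Let $F$ be a step object, constant on $(0,1/n]$ with $n\geq3$. Let $\psi\leq\id$ map $B$ affinely onto $(0,1/n]$ and be the identity on $A$ and $C$. Then $\psi^*F\in\cM$, and the cone of $\psi^*F\to F$ is supported on $B$. Hence $\cF\subseteq\cL'$.

Now let $M\in\cL$, and let $\eps$ be small. In $\cL/\cL'$ the map $t_1^\eps$ of $M$ is invertible by Lemma \ref{lem:cut}(3), and zero by Proposition \ref{prop:separate}. So $M\in\cL'$.
\end{proof}

\begin{lemma}\label{lem:orthogonal}
Every morphism in $\cL/\cN$ from an object of $\cM$ to an object of $\cT$ is zero.
\end{lemma}

\begin{proof}
Let $\chi\geq\id$ map $I$ affinely onto $B$ and be the identity on $C$. For $M\in\cM$ the fiber of $M\to\chi^*M$ lies in $\cT_A\subseteq\cN$. So we may assume that the source $M$ is constant on all of $I$. A morphism in $\cL/\cN$ from $M$ to $T'\in\cT$ is a fraction $M\to T\leftarrow T'$, where the second map has cone in $\cN$, and hence $T\in\cT$. It therefore suffices to show that every morphism $f\colon M\to T=\iota_IV$ of $\cL$ vanishes in the quotient.

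Since $M$ is constant on $I$, the diagram $\gr_IM$ is a constant diagram $\underline W$. By adjunction $f$ factors as
$$
M\longrightarrow\iota_I\underline W\xrightarrow{\ \iota_I(g)\ }\iota_IV
$$
for some $g\colon\underline W\to V$. The object $W$ need not be dualizable.

Put $y=-2/9$ and $z=-1/9$. Let $\psi\geq\id$ map $A$ affinely onto $(z,0]$ and be the identity on $B$ and $C$. The fiber of $T\to\psi^*T=\iota_I(\psi^*V)$ lies in $\cT_A$, so we may compose $f$ with this map. On $I$ the constant maps with values $y$ and $z$ satisfy $y\leq z\leq\psi$, and precomposition with any of these maps leaves $\underline W$ unchanged. By naturality, the composite $\underline W\to V\to\psi^*V$ factors as
$$
\underline W\longrightarrow\underline{V_y}\longrightarrow\underline{V_z}\longrightarrow\psi^*V.
$$
The map $V_y\to V_z$ is obtained by applying $\gr_{-1/3,z}$ to $t_1^{1/9}\colon T\langle-e_1/9\rangle\to T$. By Proposition \ref{prop:separate} and Lemma \ref{lem:values}, it factors through an object $W'\in\LPerf(D_1')$. So $M\to\psi^*T$ factors through $\kappa(W')\in\cN$.
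\end{proof}

By Lemmas \ref{lem:mv}, \ref{lem:generate} and \ref{lem:orthogonal}, every localizing invariant $E$ sends \eqref{eq:square} to a pushout. Proposition \ref{prop:swindle} gives $E(\cT)=0$, and Lemma \ref{lem:corners} identifies the left column. This produces the cofiber sequence. The square and the functors $\rho^*$, $\ev$ and $\kappa$ involve only the first weight, so they are $\LPerf(X')$-linear, and by construction they commute with strict pullback. Theorem \ref{thm:main}(1) is proved.

\section{Globalizing}\label{sec:global}

To pass from divisors to arbitrary log regular schemes we need invariance under log blow-ups.

\subsection{Proof of Theorem \ref{thm:invariance}}
By descent we may assume that $X$ is affine, and that $Y$ is pulled back from $\cA_{\Sigma,\Lambda}\to\cA_P$. The map $g\colon\irs Y\to\irs X$ does not depend on $\Lambda$. It is obtained, by passing to the quotient and changing base, from the toric morphism
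$$
\bigcup_{\gamma\in\Sigma}\Spec\bZ[\gamma^\vee\cap P_\bQ^\gp]\longrightarrow\Spec\bZ[P_\bQ].
$$
So $g_*$ satisfies base change and the projection formula. We have $g_*\cO\simeq\cO$, by the vanishing theorem for proper birational toric morphisms \cite[(11.3)]{Kato}, applied to each lattice $\frac1nP^\gp$. An interior element $\varpi\in P$ is positive on $\gamma\setminus0$ for all $\gamma\in\Sigma$, so $g^*\fm\simeq\fm$ by \eqref{eq:m}. It follows that $g^*$ and $g_*$ preserve almost sheaves, and that $g^*$ is fully faithful. It remains to show that an almost sheaf $N$ with $g_*N=0$ is zero.

Since all the pullbacks are fully faithful, we are free to refine $\Sigma$. So we can suppose that $\Sigma$ consists of the domains of linearity of a function $\phi=\min(q_0,\dots,q_d)$ with $q_l\in P$. Consider the line bundles $L_n=\cO(-\phi/n)$ on $\irs Y$. The surjection $\bigoplus_l\cO(-q_l/n)\to L_n$ defines an affine morphism from $\irs Y$ to a $\mathbb P^d$-bundle over $\irs X$, under which $\cO(1)$ pulls back to $L_n$. By Beilinson's decomposition of this bundle, for every $e\in\bZ$ the object $L_1^e=L_n^{ne}$ has a filtration with $d+1$ graded pieces
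$$
g^*W_l\otimes L_n^l,\qquad0\leq l\leq d,\qquad W_l\in\Perf(\irs X).
$$
The point is that the length of this filtration does not depend on $n$.

Choose an integer $c>0$ with $q_0\leq c\varpi$ on $P^\vee$. Then $0\leq l\phi/n\leq cd\varpi/n$, so the map $\tau_{cd/n}$ of $L_n^l$ factors through $\cO$. Hence the map $\tau_{cd/n}$ of $g_*(N\otimes L_n^l)$ factors through $g_*N=0$. By $(*)$, the object $g_*(N\otimes L_1^e)$ is killed by $\tau_{cd(d+1)/n}$. It is an almost sheaf and $n$ is arbitrary, so it vanishes. This holds for all $e$, and $L_1$ is the pullback of $\cO(1)$ along an affine morphism. Therefore $N=0$.\qed

\subsection{End of the proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:resolution} and Theorem \ref{thm:invariance} we may assume that $X$ is regular, with simple normal crossings boundary $D_1+\dots+D_r$. We argue by induction on $r$, the case $r=0$ being trivial.

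Let $r=1$, and let $\Perf_{D_1}(X)$ be the category of perfect complexes supported on $D_1$. For $M\in\cM$ the restrictions of $M$ and of $\ev(M)$ to $U$ are naturally equivalent. So by using $\ev$ on the left column and restriction to $U$ on the right column, we map \eqref{eq:square} to the square
$$
\xymatrix{\Perf_{D_1}(X)\ar[r]\ar[d]&0\ar[d]\\ \Perf(X)\ar[r]&\Perf(U).}
$$
K-theory takes this square to a pushout, by the localization theorem \cite{TT}. The map of squares is a K-theory equivalence on $\cM$ and on $\cT$. On $\cN$ it is identified by Lemma \ref{lem:corners} with $i_*\colon K(D_1)\to K(\Perf_{D_1}(X))$. This is an equivalence by d\'evissage \cite{Q}, because $X$ and $D_1$ are regular. Hence $K(\cL)\simeq K(U)$, and the two cofiber sequences agree.

For $r>1$ restrict the sequence of part (1) to $X^\circ=X\setminus(D_2\cup\dots\cup D_r)$. By induction this is an equivalence on the first two terms, and hence on the third. On $X^\circ$ only one divisor is left, so we are in the previous case. This proves (3) and the first assertion of (2).

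If $X$ is log smooth over $k$, all strata are smooth, so their products with $S$ are regular. Thus d\'evissage holds for $K(\Perf(S)\otimes_k-)$ as well, and the same proof applies.\qed

\section{The McKay correspondence}

Let $X$ be a log scheme with a section $\varpi$ of its characteristic sheaf $\overline M_X$ that is interior in every stalk. Such a section is provided by a vertical morphism to a base with a chart by $\bN$. If the log structure is locally free, as in \cite{SST}, one can also take the sum of the generators.

Consider the log alterations of $X$ that are locally pulled back from the stacks $\cA_{\Sigma,\Lambda_n}$, where $\Lambda_n=P^\gp+\bZ\varpi/n$. They are obtained by extracting a root of $\varpi$ and then performing a log modification. They form an inverse system $X_\infty^\val$, the reduced valuativization, and $\Perf(X_\infty^\val)$ is the colimit of their categories of perfect complexes. When $X$ has a chart, we call a subcategory of $\LPerf(X)$ \emph{dense} if all the maps $\tau_\eps$ of all objects factor through it.

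\begin{theorem}\label{thm:mckay}
There are canonical fully faithful symmetric monoidal functors
$$
\Perf(\irs X)\longrightarrow\LPerf(X)\longleftarrow\Perf(X^\val_\infty),
$$
compatible with strict base change. If $X$ has a chart $X\to\cA_P$ and $\varpi$ comes from an interior element of $P$, then both have dense image.
\end{theorem}

\begin{proof}
Full faithfulness is a local question, so the statements about $\irs X$ follow from Proposition \ref{prop:approx}. For the same reason, and since $\pi_*\cO\simeq\cO$, the functor $\Perf(Y)\to\LPerf(Y)$ is fully faithful for every log alteration $Y$ of $X$. By Theorem \ref{thm:invariance} its target is $\LPerf(X)$. Passing to the colimit we get the second functor.

Its image $\cV$ is thick and stable under the twists $M\mapsto M(\eps)$. By $(*)$, the objects on which all $\tau_\eps$ vanish modulo $\cV$ form a thick subcategory. If this contains the finite objects, then by Proposition \ref{prop:approx} it contains everything. Since $\cV$ is stable under tensoring with $\Perf(X)$, we only need to consider the line bundles $\cO(m)$, for $m\in P^\gp_\bQ$.

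Let $\Delta$ be the compact polytope $\{\varpi=1\}\subseteq P^\vee$. Let $\mathcal P$ be the set of functions on $\Delta$ obtained from $P^\gp+\bQ\varpi$ by taking finitely many maxima and minima. Given $x\neq y$ in $\Delta$ and rationals $a\leq b$, there are $u\in P^\gp$ and $c\in\bQ$ with $u(x)+c<a$ and $u(y)+c>b$. Then $\max(a,\min(b,u+c))\in\mathcal P$ takes the values $a$ and $b$ at $x$ and $y$. By the lattice form of the Stone--Weierstrass theorem, $\mathcal P$ is uniformly dense in the continuous functions on $\Delta$.

So there is a $\phi\in\mathcal P$ with $m\leq\phi\leq m+\eps$. Its homogeneous extension defines a line bundle $\cO(\phi)$ on some $\cA_{\Sigma,\Lambda_n}$, and $\tau_\eps$ factors as $\cO(m)\to\cO(\phi)\to\cO(m+\eps\varpi)$.
\end{proof}

\begin{remark}
We have not used the pull-push functors of \cite{SST}, and we point out that at a finite level these need not be equivalences. Let $Y$ be the minimal resolution of the $A_4$ singularity $\bA^2/\mu_5$, with toric divisors $E_0,\dots,E_5$. Pull-push through the normalized fiber product sends the tautological line bundles on $[\bA^2/\mu_5]$ to the line bundles $N_a=\cO_Y(\sum_l\lfloor al/5\rfloor E_l)$. The coefficients of $N_3\otimes N_2^{-1}$ are $(0,0,1,0,1,1)$. So this bundle has degree $-2$ on $E_2$, and $\mathrm{Ext}^1(N_2,N_3)\neq0$. Thus neither this functor nor its transpose is an equivalence.
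\end{remark}

\begin{thebibliography}{99}

\bibitem{AHI} T. Annala, M. Hoyois and R. Iwasa. Atiyah duality for motivic spectra. arXiv:2403.01561.

\bibitem{AP} T. Annala and P. Pstr\c{a}gowski. A note on weight filtrations at the characteristic. arXiv:2502.19626.

\bibitem{BH} Q. Bai and Y. Hu. Toric mirror symmetry for homotopy theorists. arXiv:2501.06649.

\bibitem{BLPO} F. Binda, T. Lundemo, D. Park and P. A. {\O}stv{\ae}r. A Hochschild--Kostant--Rosenberg theorem and residue sequences for logarithmic Hochschild homology. arXiv:2209.14182.

\bibitem{BPO} F. Binda, D. Park and P. A. {\O}stv{\ae}r. Logarithmic motivic homotopy theory. arXiv:2303.02729.

\bibitem{BGT} A. Blumberg, D. Gepner and G. Tabuada. A universal characterization of higher algebraic K-theory. \emph{Geom. Topol.} 17, 2013.

\bibitem{BV} N. Borne and A. Vistoli. Parabolic sheaves on logarithmic schemes. \emph{Adv. Math.} 231, 2012.

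\bibitem{CDGO} F. Chazal, V. de Silva, M. Glisse and S. Oudot. \emph{The structure and stability of persistence modules}. Springer, 2016.

\bibitem{CT} D.-C. Cisinski and G. Tabuada. Symmetric monoidal structure on non-commutative motives. \emph{J. K-Theory} 9, 2012.

\bibitem{De} P. Deligne. Th\'eorie de Hodge II. \emph{Publ. Math. IH\'ES} 40, 1971.

\bibitem{DHKRS} H. Dell, X. Hu, P. Kennedy-Hunt, K. Manali Rahul and M. Schimpf. Coherent sheaves in logarithmic geometry. arXiv:2604.05053.

\bibitem{Ef} A. I. Efimov. K-theory and localizing invariants of large categories. arXiv:2405.12169.

\bibitem{GR} O. Gabber and L. Ramero. \emph{Almost ring theory}. Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{HM} L. Hesselholt and I. Madsen. On the K-theory of local fields. \emph{Ann. of Math.} 158, 2003.

\bibitem{Kato} K. Kato. Toric singularities. \emph{Amer. J. Math.} 116, 1994.

\bibitem{KNP} A. Krause, T. Nikolaus and P. P\"utzst\"uck. Sheaves on manifolds. Lecture notes, 2024.

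\bibitem{KZ} T. Kuwagaki and B. Zhang. Almost mathematics, persistence module, and Tamarkin category. arXiv:2503.15933.

\bibitem{Lu} T. Lundemo. On the residue sequence in logarithmic topological cyclic homology. arXiv:2506.14545.

\bibitem{Ni} W. Nizio\l. Toric singularities: log-blow-ups and global resolutions. \emph{J. Algebraic Geom.} 15, 2006.

\bibitem{Ni2} W. Nizio\l. K-theory of log-schemes I. \emph{Doc. Math.} 13, 2008.

\bibitem{Ol} M. Olsson. Logarithmic geometry and algebraic stacks. \emph{Ann. Sci. \'Ecole Norm. Sup.} 36, 2003.

\bibitem{Pa} D. Park. Construction of logarithmic cohomology theories I. arXiv:2503.01043.

\bibitem{PW} E. Pedersen and C. Weibel. K-theory homology of spaces. In \emph{Algebraic topology}, Lecture Notes in Math. 1370, Springer, 1989.

\bibitem{Q} D. Quillen. Higher algebraic K-theory I. In Lecture Notes in Math. 341, Springer, 1973.

\bibitem{SST} S. Scherotzke, N. Sibilla and M. Talpo. On a logarithmic version of the derived McKay correspondence. \emph{Compos. Math.} 154, 2018.

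\bibitem{SST2} S. Scherotzke, N. Sibilla and M. Talpo. Parabolic semi-orthogonal decompositions and Kummer flat invariants of log schemes. arXiv:1803.06398.

\bibitem{TV} M. Talpo and A. Vistoli. Infinite root stacks and quasi-coherent sheaves on logarithmic schemes. \emph{Proc. Lond. Math. Soc.} 116, 2018.

\bibitem{TT} R. Thomason and T. Trobaugh. Higher algebraic K-theory of schemes and of derived categories. In \emph{The Grothendieck Festschrift III}, Birkh\"auser, 1990.

\bibitem{Va} D. Vaintrob. Categorical logarithmic Hodge theory, I. arXiv:1712.00045.

\end{thebibliography}

\end{document}
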